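# Large stable CMC surfaces and isoperimetric regions in asymptotically hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every asymptotically hyperbolic 3-dimensional end with timelike mass vector and decay order $\tau>3/2$ is foliated near infinity by constant mean curvature (CMC) spheres. We prove this, and we show that the leaves are the only stable CMC surfaces enclosing a fixed large ball. For $\tau>2$ and scalar curvature at least $-6$, we show that the leaves bound the unique isoperimetric regions of large volume, unless the manifold is hyperbolic space.

## 1. Introduction

Let $(\mathbb H^3,b)$ be the unit hyperboloid in Minkowski space $\mathbb R^{1,3}$, with connection $D$. Let $r$ be the distance from $o=(1,0)$, so that $x^0=\cosh r$. An *asymptotically hyperbolic end of order* $\tau>3/2$ is a smooth metric $g=b+h$ on $\{r\ge r_0\}$ with
$$|h|+|Dh|+|D^2h|=O(e^{-\tau r}),\qquad R_g+6=O(e^{-\upsilon r})\ \text{ for some }\upsilon>3. \tag{1}$$
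For $a\in\mathbb R^{1,3}$ put $V_a=-\langle a,x\rangle$ and
$$U_a=V_a(\operatorname{div}h-d\operatorname{tr}h)+(\operatorname{tr}h)\,dV_a-h(DV_a,\cdot).$$
The mass vector $\mathbf m$ of Chruściel–Herzlich [CH] is defined by
$$-16\pi\langle\mathbf m,a\rangle=\lim_{\rho\to\infty}\int_{\{r=\rho\}}U_a(\partial_r).$$
The order $3/2$ is the threshold for this definition. If $\mathbf m$ is timelike, we apply an isometry of $\mathbb H^3$ to arrange $\mathbf m=(m,0)$.

Unless stated otherwise, surfaces are closed, connected and embedded. A surface *encloses* $B_\rho=\{r<\rho\}$ if it separates $B_\rho$ from infinity. A CMC surface is *stable* if
$$Q(\varphi,\varphi)=\int_\Sigma|\nabla\varphi|_g^2-\big(|A_g|^2+\operatorname{Ric}_g(\nu_g,\nu_g)\big)\varphi^2\,d\mu_g\ge0\quad\text{whenever }\int_\Sigma\varphi\,d\mu_g=0 .$$

### Previous results

Rigger [R] constructed CMC foliations for metrics asymptotic to Schwarzschild–anti-de Sitter. Neves and Tian [NT1, NT2] proved existence and uniqueness for these metrics and for metrics with positive mass aspect. Their uniqueness theorems assume a pinching condition between $\max r$ and $\min r$ on the surface. The best results since are the following.

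* Nerz [N] constructed the foliation for timelike $\mathbf m$ and $\tau>5/2$, and pointed out the gap to $3/2$. His uniqueness theorem concerns spheres with $\max r\le\zeta\min r$, where $\zeta<7/6$ depends on the decay.
* Chodosh, Eichmair, Shi and Zhu [CESZ] treated metrics asymptotic to Schwarzschild–anti-de Sitter with $m>0$. They proved uniqueness among stable spheres that enclose a large ball and satisfy an a priori bound on the Hawking mass.
* For $R_g\ge-6$, Chodosh [C] proved that large isoperimetric regions exist when $\tau=3$, and are unique for compact perturbations of Schwarzschild–anti-de Sitter. Uniqueness was extended in [CESZ] to metrics asymptotic to that model.

### New results

**Theorem 1.** *Let $g$ satisfy (1) with $\tau>3/2$ and $\mathbf m=(m,0)$, $m\neq0$.*

*(a) A neighbourhood of infinity is smoothly foliated by spheres $\Sigma_s$, $s>s_0$, of mean curvature $2\coth s$. As $s\to\infty$, $\sup_{\Sigma_s}|r-s|\to0$ and the Hawking mass of $\Sigma_s$ tends to $m$. The leaves are strictly stable if $m>0$ and unstable if $m<0$.*

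*(b) There is $\rho_0$ such that every stable CMC surface enclosing $B_{\rho_0}$ is a leaf.*

Part (b) is the hyperbolic counterpart of the theorem of Qing and Tian [QT]. It assumes nothing about genus, outer radius or Hawking mass, so it is new even for Schwarzschild–anti-de Sitter asymptotics.

The enclosing hypothesis cannot be dropped. If $\mu\ge0$ is nonzero and vanishes on an open set, the metric $dr^2+(\sinh^2r+\mu(\theta)e^{-r})g_{S^2}$ has future timelike mass and contains arbitrarily large hyperbolic balls.

For the second theorem, as in [C, CESZ], the perimeter of a region includes the part of $\partial M$ that the region does not cover. Let $I_b$ be the isoperimetric profile of $\mathbb H^3$. For $\tau>2$ the renormalized volume [BC] is $\mathcal V(g)=\lim_{\rho\to\infty}(|B_\rho|_g-|B_\rho|_b)$, where $B_\rho\subset M$ includes the compact core.

**Theorem 2.** *Let $(M,g)$ be a connected orientable 3-manifold that is the union of a compact set and an end satisfying (1) with $\tau>2$. Assume that $R_g\ge-6$, and that $\partial M$ is empty or has mean curvature $2$ with respect to the normal $n$ pointing into $M$. Assume that $(M,g)$ is not $\mathbb H^3$.*

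*Then for every large $v$ there is exactly one isoperimetric region of volume $v$. It is the compact region cut off by a leaf $\Sigma_s$, and its perimeter is*
$$I_b(v)-2\mathcal V(g)+8\sqrt2\,\pi^{3/2}m\,v^{-1/2}+o(v^{-1/2}).$$

Under these hypotheses $\mathbf m$ is future timelike by the positive mass theorem [CH, §4], so Theorem 1 applies. Theorem 2 is the hyperbolic counterpart of [CESY]. It needs no model metric, no mass aspect, and no outermost condition on the horizon. We do not treat the isoperimetric problem for $\tau\le2$.

### Method

The key idea comes from Kröncke and Wolff [KW], who study cross-sections of a light cone. They normalize a cross-section by a Lorentz boost, prove that it is nearly round in the boosted frame, and use a Kazdan–Warner identity to show that the mass forces the boost to be small. Kazdan–Warner identities also appear in [NT1, NT2].

We send a CMC surface to the light cone by $x\mapsto x+\nu$. Two estimates in §3 then let this scheme run with no a priori bound on the boost and at decay $\tau>3/2$.

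## 2. Passing to the light cone

In §§2–6, the symbols $\nu$, $A$, $\bar H=\operatorname{tr}A$ and $d\mu$ refer to $b$, while $H$ is the mean curvature for $g$. The Gauss equation gives
$$|A_g|^2+\operatorname{Ric}_g(\nu_g,\nu_g)=\tfrac34(H^2-4)-K_g+\tfrac12\big(|\mathring A_g|^2+R_g+6\big). \tag{2}$$
If any ambient metric is varied in a direction $k$, the mean curvature of a fixed surface varies by
$$2\dot H(k)=(d\operatorname{tr}k-\operatorname{div}k)(\nu)-\operatorname{div}_\Sigma k(\nu,\cdot)^\top-\langle A,k\rangle. \tag{3}$$

**Lemma 3.** *Stable CMC surfaces with bounded $H$ in an asymptotically hyperbolic manifold have uniformly bounded curvature. If $\Sigma_j$ are stable, $H_j\to2$ and $\min_{\Sigma_j}r\to\infty$, then $\sup|A-I|\to0$.*

*Proof.* By da Silveira [dS], a complete noncompact stable CMC immersion is a plane in $\mathbb R^3$, and is a horosphere in $\mathbb H^3$ if $H=2$.

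If the curvature were unbounded, rescaling at its maximum and using Schauder estimates would give a nonflat complete stable minimal surface in $\mathbb R^3$. This proves the first claim. For the second, move arbitrary points of $\Sigma_j$ to $o$ by isometries. A subsequence converges locally in $C^2$ to a complete stable immersion in $\mathbb H^3$ with $H=2$. It is noncompact by the maximum principle, so it is a horosphere. ∎

Call a surface *pinched* if it encloses $B_{r_0}$, has constant $H$, and satisfies $\frac12I\le A\le2I$. For a CMC surface enclosing a large ball, comparison with coordinate spheres at the nearest and farthest points shows that $H$ is close to $2$. So by Lemma 3, **a stable CMC surface enclosing a sufficiently large ball is pinched.**

Until the end of §6 we decrease $\tau$ so that $\tau<2$ and $2\tau\le\upsilon$. Let $\Sigma$ be pinched with $\rho=\min_\Sigma r$ large, and put
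$$\varepsilon=e^{-\rho},\qquad\sigma=2\tau-3\in(0,1),\qquad\eta=\varepsilon^{\tau-1},\qquad\text{so that }\eta^2=\varepsilon^{1+\sigma}.$$
Constants, and the terms $o(1)$ as $\rho\to\infty$, depend only on $\tau$, $r_0$, $m$ and the constants in (1).

We use the hyperbolic Gauss map, following Epstein (see [EGM]). Write
$$x+\nu=w^{-1}(1,\xi),\qquad\xi\in S^2 .$$
Since $d(x+\nu)=I+A$, we have $w^{-2}\xi^*g_0=b((I+A)\cdot,(I+A)\cdot)$, where $g_0$ is the round metric. So $\xi$ is a diffeomorphism, and we use it to identify $\Sigma$ with $S^2$. The symbols $\nabla$, $\Delta$, $d\xi$, $\|\cdot\|_t$, and integrals written without a measure refer to $g_0$.

Put
$$q=w^2+|\nabla w|^2,\qquad N=|\nabla^2w|+q/w,\qquad T=\nabla^2w-\tfrac12(\Delta w)g_0 .$$
Differentiating $\langle x,(1,\xi)\rangle=-w$ and using $\langle x,x\rangle=-1$ gives
$$x=\frac{1+q}{2w}(1,\xi)-(0,w\xi+\nabla w),\qquad\nu^0=\frac{1-q}{2w}. \tag{4}$$
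Comparing $dx$ with $d(x+\nu)$ modulo $(1,\xi)$ gives
$$(I+A)^{-1}=\tfrac12I-P,\qquad P=w\nabla^2w+\tfrac12(w^2-|\nabla w|^2)I. \tag{5}$$

Everywhere $w=x^0-\vec x\cdot\xi\ge e^{-r}$. Since $\Sigma$ bounds a convex body containing $o$, we have $\nu^0>0$. So (4) shows that $w=e^{-r}$ at critical points of $w$, and hence $\max w=\varepsilon$.

The eigenvalues of $P$ lie in $[-\frac16,\frac16]$, and $w\nabla q=(2P+q)\nabla w$. Evaluating at a maximum of $q$ gives $q\le1/3$. Consequently
$$\begin{gathered}w\asymp e^{-r},\qquad x^0\asymp\nu^0\asymp w^{-1},\qquad d\mu\asymp w^{-2}d\xi,\qquad|\nabla^\Sigma x^0|=|\nabla w|/w,\\ |\mathring A|\asymp w|T|,\qquad|A-I|\le CwN\le C,\qquad w+|\nabla w|+|x-\nu|\le CN .\end{gathered} \tag{6}$$
Here and below, $|\cdot|$ on $\mathbb R^{1,3}$ is the Euclidean norm. Finally set $E=\bar H-H$, so that $|E|\le Cw^\tau$.

## 3. Two estimates independent of the outer radius

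**Lemma 4.** *For $0<\gamma<1$ and every smooth $w>0$ on $S^2$,*
$$\int N^2w^{-\gamma}\le C_\gamma\int(|T|^2+w^2)w^{-\gamma}.$$

*Proof.* Put $[f]=\int fw^{-\gamma}$, $y=|\nabla w|^2/w$ and $\Theta=T(\nabla w,\nabla w)/w$. Integrate the divergences of $w^{-\gamma}y\nabla w$ and $w^{-\gamma}(2T\nabla w-\Delta w\nabla w)$. Since $\operatorname{div}T=\frac12\nabla\Delta w+\nabla w$, this gives
$$[2y\Delta w+2\Theta-(\gamma+1)y^2]=0,$$
$$[2|T|^2+2wy-(\Delta w)^2-2\gamma\Theta+\gamma y\Delta w]=0 .$$
Combining the two identities,
$$[(\Delta w-y)^2]+\tfrac12\gamma(1-\gamma)[y^2]=[2|T|^2+(2-3\gamma)\Theta+2wy].$$
As $|\Theta|\le|T|y$, Young's inequality finishes the proof. ∎

**Proposition 5.** *We have $\int w^{\tau-2}N\le C\varepsilon^\sigma$, $\ \|N\|_2\le C\eta$, and $\sup|A-I|=o(1)$.*

*Proof.* On $\Sigma$ we have $\nabla_\Sigma^2x^0=x^0I-\nu^0A$, and the Codazzi equation gives $\operatorname{div}_\Sigma\mathring A=\frac12dE$. Hence we have the Minkowski-type identity
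$$\int\nu^0|\mathring A|^2d\mu=-\frac12\int E\,(2x^0-\bar H\nu^0)\,d\mu .$$
By (6), $|2x^0-\bar H\nu^0|\le CN$. Let $\gamma=4-2\tau=1-\sigma$ and $\mathcal N^2=\int N^2w^{-\gamma}$. Then
$$\int|T|^2w^{-1}\le C\int w^{\tau-2}N\le C\mathcal N .$$
Lemma 4 gives $\mathcal N^2\le C\varepsilon^\sigma\mathcal N+C\varepsilon^{1+\sigma}$, so $\mathcal N\le C\varepsilon^\sigma$. This proves the first bound. The second follows from $\int N^2\le\varepsilon^\gamma\mathcal N^2$.

Thus $\int|A-I|^2d\mu\le C\eta^2$. Since $A$ is uniformly Hölder continuous by Schauder estimates, the last claim follows. ∎

The pointwise bound on $E$ is too weak when $\tau<2$. The decay of the scalar curvature supplies the missing cancellation. Put $\ell_a(\xi)=-\langle a,(1,\xi)\rangle$.

**Proposition 6.** *For every $a\in\mathbb R^{1,3}$,*
$$\int E\,\frac{\ell_a}{w}\,d\mu=16\pi m\,a^0+O(|a|\varepsilon^\sigma). \tag{7}$$
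*Moreover*
$$E\,d\mu=(\operatorname{div}Y+Z_0)\,d\xi,\qquad|Y|\le C\eta,\qquad|Z_0|\le C\eta\,(1+N)+Cw^{\tau-2}|\nabla w| . \tag{8}$$

*Proof.* Since $D^2V_a=V_ab$, the divergence of $U_a$ is $V_a$ times the linearized scalar curvature of $h$. So
$$|\operatorname{div}U_a|\le C|a|e^{(1-2\tau)r}. \tag{9}$$
Put $X=h(\nu,\cdot)^\top$. By (3),
$$U_a(\nu)=2V_aE-\operatorname{div}_\Sigma(V_aX)+\langle(\partial_\nu V_a)I-V_aA,h\rangle+O(|a|w^{2\tau-1}). \tag{10}$$
By (6), the third term is $O(|a|w^\tau N)$. Also $\ell_a/w=V_a+\partial_\nu V_a=2V_a+O(|a|N)$. Integrate (9) over the exterior of $\Sigma$ and apply Proposition 5. This gives (7).

For (8), take $a=o$, so that $V_a=x^0$. Define a 1-form by radial integration,
$$\alpha=\int_{r_0}^r\iota_{\partial_r}(*U_o)\,dr .$$
As $\tau<2$, we have $|\alpha|_b\le Ce^{(1-\tau)r}$. By the homotopy formula and (9), $*U_o-d\alpha$ is a bounded multiple of the area form of the unit sphere, so its $b$-norm is $O(e^{-2r})$.

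Restricting to $\Sigma$ and using (10), we find
$$2x^0E\,d\mu=d\alpha'+O(w^2+w^\tau N)\,d\mu,\qquad|\alpha'|_b\le Cw^{\tau-1}.$$
Divide by $2x^0$ and define $Y$ by $\iota_Yd\xi=\alpha'/2x^0$. The additional term $dx^0\wedge\alpha'/2(x^0)^2$ is $O(w^{\tau-2}|\nabla w|)\,d\xi$ by (6). ∎

Put $u=-\log w$ and $c=(H-2)/(H+2)$. The trace of (5) gives $(1-\Delta u)d\xi=(\det A-1)d\mu=K_bd\mu$. Also $e^{2u}d\xi=\det(I+A)d\mu$. Substituting $\bar H=H+E$, we obtain
$$1-\Delta u=ce^{2u}+\mathcal E,\qquad\mathcal E\,d\xi=\Big(E+\frac{E^2-2|\mathring A|^2}{H+2}\Big)d\mu . \tag{11}$$
Thus $\mathcal E=\operatorname{div}Y+Z_0+Z_1$ with $|Z_1|\le C(\eta^2+N^2)$.

Proposition 5 gives $\|Z_0+Z_1\|_1=o(1)$. Integrating (11) shows that $c\int e^{2u}=4\pi+o(1)$, so $c>0$. We may therefore write $H=2\coth s$, and then $c=e^{-2s}$.

The function $\Delta u$ is the sum of $-\operatorname{div}Y$ and a function bounded in $L^1$, so $\|\nabla u\|_{3/2}\le C$. Since $w^{\tau-2}|\nabla w|\le\eta|\nabla u|$, we conclude that
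$$\|Y\|_\infty+\|Z_0\|_{3/2}\le C\eta,\qquad\|Z_1\|_1\le C\eta^2 . \tag{12}$$

## 4. A perturbed Liouville equation

Say that a function has *size at most* $\delta$ if it equals $\operatorname{div}Y+Z$ with $\|Y\|_2+\|Z\|_1\le\delta$. When the function is viewed as a 2-form, this notion is conformally invariant. If $\Delta f$ has size at most $\delta$ and $\int f=0$, then
$$\|\nabla f\|_{3/2}\le C\delta,\qquad\int e^{|f|/C\delta}\le C . \tag{13}$$
For the $Y$ part, this is the energy estimate and Trudinger's inequality. For the $Z$ part, it follows from Green's formula and Jensen's inequality, as in [BM].

For $p\in\mathbb H^3$, let $g_p=\ell_p^{-2}g_0$ be the boosted round metric, with area element $d\mu_p$. Its first eigenfunctions are $\ell_a/\ell_p$ with $a\perp p$.

**Lemma 7.** *There are universal constants $\delta_0,C>0$ with the following property. If $1-\Delta v-e^{2v}$ has size at most $\delta\le\delta_0$, then $e^{2v}g_0=e^{2\beta}g_p$ for some $p$ and $\beta$ with $\int e^{|\beta|/C\delta}d\mu_p\le C$.*

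*Proof.* Let $\mu=e^{2v}d\xi$, which has mass $4\pi+O(\delta)$. By Hersch's lemma, after a Möbius transformation we may assume that $\int\xi\,d\mu=0$. We prove the estimate with $p=o$.

Write $v=z+f$, where $f$ satisfies (13) and
$$z=G\mu+\text{const},\qquad G\mu(\xi)=\frac1{2\pi}\int\log\frac2{|\xi-\xi'|}\,d\mu(\xi') .$$

*Step 1: $\|z\|_\infty\to0$ as $\delta\to0$.* Take a sequence with $\delta_j\to0$. Apply translations and dilations in a stereographic chart so that the new measures $\mu_j'$ give mass at most $\pi$ to every unit disc, with equality for the disc at the origin. Decompose the new functions $v'_j$ as above, and pass to a weak limit $\mu'$.

By Jensen's inequality, $e^{2G\mu_j'}$ is bounded in $L^{3/2}_{\rm loc}(\mathbb R^2)$. Also $G\mu'_j\to G\mu'$ in $L^1$, and $e^{2f_j'}\to1$ in every $L^t$ with $t<\infty$. The normalization on the unit disc then forces the additive constants to converge. Hence $e^{2v_j'}\to e^{2v'}$ in $L^{4/3}_{\rm loc}(\mathbb R^2)$.

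By elliptic regularity, $e^{2v'}g_0$ is a smooth metric of curvature $1$ and finite area on $\mathbb R^2$. By Chen–Li [CL], such a metric is a round sphere of area $4\pi$. So $\mu'$ has no mass at infinity, and the same argument gives convergence in $L^{4/3}(S^2)$.

The transformations we applied stay in a compact set. Otherwise a subsequence of the balanced measures $\mu_j$ would converge to a point mass. Thus $e^{2v_j}$ subconverges in $L^{4/3}$ to the density of a balanced round metric, which is $1$. This gives $z_j\to0$ uniformly.

*Step 2: the estimate.* We have
$$-(\Delta+2)z=2f+(e^{2v}-1-2v)+O(\delta),\qquad\|e^{2v}-1-2v\|_2\le C(\delta+\|z\|_\infty)^2 .$$
The balancing condition bounds $|\int\xi z|$ by $C\delta+C(\delta+\|z\|_\infty)^2$. So
$$\|z\|_\infty\le C\|z\|_{H^2}\le C\delta+C(\delta+\|z\|_\infty)^2 .$$
By Step 1, $\|z\|_\infty\le C\delta$. ∎

## 5. The mass controls the boost

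Apply Lemma 7 to $v=u-s$ with $\delta=C\eta$. We obtain $p$ and $\beta$ with $w=e^{-s-\beta}\ell_p$ and
$$(1-\Delta_{g_p}\beta-e^{2\beta})\,d\mu_p=\mathcal E\,d\xi,\qquad\int e^{|\beta|/C\eta}d\mu_p\le C . \tag{14}$$
At this stage $p$ may be arbitrarily far from $o$.

Let $f=\ell_a/\ell_p$, where $a\perp p$ and $\langle a,a\rangle=1$. Testing (14) with $f$ gives a linearized Kazdan–Warner identity:
$$\int f\mathcal E=\int f\,(1+2\beta-e^{2\beta})\,d\mu_p=O(\eta^2). \tag{15}$$

**Proposition 8.** *We have $|\vec p\,|\le C\varepsilon^\sigma$, $\ \sup_\Sigma|r-s|\le C\varepsilon^\sigma$, and*
$$\int\mathcal E=16\pi m\,\varepsilon+O(\eta^2). \tag{16}$$

*Proof.* Let $\beta_*$ be the mean of $\beta$ with respect to $d\xi$. Put $\hat\beta=\beta-\beta_*$ and $\lambda=e^{-s-\beta_*}$, so that $w=\lambda\ell_pe^{-\hat\beta}$.

By (12) and (14), $\Delta\beta\,d\xi=(1-e^{2\beta})d\mu_p-\mathcal E\,d\xi$ has size at most $C\eta$. So (13) holds in the original frame, uniformly in $p$:
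$$\|\nabla\hat\beta\|_{3/2}\le C\eta,\qquad\int e^{|\hat\beta|/C\eta}\le C. \tag{17}$$

Averaging $\log w\le\log\varepsilon$ over $S^2$ gives $\lambda p^0\le C\varepsilon$. By (17), every disc of radius $\varepsilon^2$ contains a point where $|\hat\beta|\le C\eta\log(1/\varepsilon)\le C\varepsilon^\sigma$. Both $w$ and $\lambda\ell_p$ are 1-Lipschitz. Hence
$$\|w-\lambda\ell_p\|_\infty\le C\varepsilon^{1+\sigma},\qquad\lambda p^0\asymp\varepsilon . \tag{18}$$

Now let $a=p$, or let $a\perp p$ with $\langle a,a\rangle=1$. Then $|a|\le\sqrt2p^0$. The function $f=\ell_a/\ell_p$ satisfies $|f|\le1$, and $\|\nabla f\|_2\le C$ by conformal invariance. Split
$$f=\lambda\ell_a/w+f_1,\qquad f_1=f\,(1-e^{\hat\beta}).$$
By (17) and Hölder's inequality, $\|f_1\|_3+\|\nabla f_1\|_1\le C\eta$. So (8) and (12) give $\int Ef_1\,d\mu=O(\eta^2)$. Together with (7) and (18), this yields
$$\int f\mathcal E=16\pi m\lambda a^0+O(\eta^2). \tag{19}$$

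If $\vec p\ne0$, choose $a=(|\vec p\,|,\,p^0\vec p/|\vec p\,|)$ and compare (19) with (15). We get $|m|\lambda|\vec p\,|\le C\varepsilon^{1+\sigma}$. By (18), $|\vec p\,|/p^0\le C\varepsilon^\sigma$, which proves the first claim.

It follows that $d\mu_p\asymp d\xi$, so $\beta_*=O(\eta)$. By (18), the quantities $w$, $\lambda$, $\varepsilon$ and $e^{-s}$ agree up to factors $1+O(\varepsilon^\sigma)$. Since $w=e^{-r}$ at the extrema of $r$, the second claim follows. Taking $a=p$ in (19) gives (16). ∎

## 6. The stability operator and the proof of Theorem 1

Let $\mathcal H_1$ be the first eigenspace of $g_p$, and let $\mathcal H=\mathbb R\oplus\mathcal H_1$. Write $\|\cdot\|$ for the $H^1(S^2)$ norm. Call a symmetric bilinear form *negligible* if its values on unit vectors are $o(1)$ in general, $O(\eta)$ when one argument lies in $\mathcal H$, and $O(\eta^2)$ when both do. Write $\equiv$ for equality modulo negligible forms.

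Interpolating between $\|N^2\|_1\le C\eta^2$ and $N^2\le C\varepsilon^{-2}$, we find a fixed $t>1$ with
$$\|N^2\|_t+\|Z_0+Z_1\|_t\le C\eta. \tag{20}$$

**Lemma 9.** *We have*
$$\tfrac14(H^2-4)\int\varphi\chi\,d\mu_g\equiv\int\varphi\chi e^{2\beta}d\mu_p, \tag{21}$$
$$Q(\varphi,\chi)\equiv\int\nabla\varphi\cdot\nabla\chi-2\int\varphi\chi e^{2\beta}d\mu_p+\int\varphi\chi\,\mathcal E . \tag{22}$$

*Proof.* The metric $g|_\Sigma$ differs from $(1+H/2)^{-2}w^{-2}g_0$ by a relative error $O(|A-I|+\varepsilon^\tau)$. This error is $o(1)$ uniformly and $O(\eta^2)$ in $L^2(d\xi)$. That proves (21) and handles the Dirichlet term of $Q$.

For the potential we use (2). The density of $(|\mathring A_g|^2+R_g+6)d\mu_g$ with respect to $d\xi$ is $O(N^2+\eta^2)$. Its contribution is negligible by Proposition 5 and (20). Since $K_bd\mu=e^{2\beta}d\mu_p+\mathcal E\,d\xi$, it remains to treat $K_gd\mu_g-K_bd\mu$.

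Put $k=h|_{T\Sigma}$. Compare the connection forms of a $b$-orthonormal frame and of its image under $(I+k)^{-1/2}$. This gives
$$K_gd\mu_g-K_bd\mu=(\operatorname{div}_\Sigma W)\,d\mu,\qquad W=\tfrac12(\operatorname{div}_\Sigma k-d\operatorname{tr}k)+O(\varepsilon^{2\tau}).$$
As $|W|\le C\varepsilon^\tau$, for $F=\varphi\chi$ we obtain
$$\Big|\int F\operatorname{div}_\Sigma W\,d\mu\Big|\le C\eta\|\nabla F\|_1\le C\eta\|\varphi\|\|\chi\| . \tag{23}$$

Suppose now that $\varphi,\chi\in\mathcal H$ have unit norm, so that $F$ is uniformly smooth. Let $\theta=\vec x/|\vec x|$. By (4), $\theta$ is the direction of $\xi-2w\nabla w/(1-w^2+|\nabla w|^2)$. Hence $|\nabla(F(\xi)-F(\theta))|\le CwN$. By the first inequality in (23), we may replace $F(\xi)$ by $F(\theta)$ at a cost $O(\eta^2)$.

In polar coordinates, the ambient Hessian of $F(\theta)$ has angular part $O(\varepsilon^2)$, mixed part $O(\varepsilon)$, and no radial part. Its ambient gradient is angular and of size $O(\varepsilon)$. Since $|\nabla^\Sigma r|\le C|\nabla w|$, we get
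$$|\nabla^2_\Sigma F(\theta)|\le C(\varepsilon^2+\varepsilon|\nabla w|)\le C\varepsilon N .$$
Integrating by parts twice bounds the integral by $C\varepsilon^{\tau-1}\int N+C\varepsilon^{2\tau-1}\le C\eta^2$. ∎

**Proposition 10.** *The form $Q$ is nondegenerate. Its index is $1$ if $m>0$ and $4$ if $m<0$. The solution $\varphi$ of*
$$Q(\varphi,\chi)=-\tfrac12(H^2-4)\int\chi\,d\mu_g\quad\text{for all }\chi \tag{24}$$
*satisfies $\sup|\varphi-1|=o(1)$.*

*Proof.* By (22), $Q\equiv Q_0+Q_1$. Here $Q_0$ is the form of $-\Delta_{g_p}-2$, and
$$Q_1(\varphi,\chi)=\int\varphi\chi\,\big(\mathcal E\,d\xi-2(e^{2\beta}-1)d\mu_p\big).$$
By (12), (14) and (20), $Q_1$ has norm $O(\eta)$. So $Q$ is uniformly nondegenerate of index $1$ on $\mathcal H_1^\perp$, and the coupling between $\mathcal H_1$ and $\mathcal H_1^\perp$ is $O(\eta)$.

Let $f\in\mathcal H_1$ with $\max f=1$. Then $f^2=\frac13+f_2$ with $-\Delta_{g_p}f_2=6f_2$. By (14), the contribution of $f_2$ to $Q_1(f,f)$ is
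$$3\int f_2(1+2\beta-e^{2\beta})\,d\mu_p=O(\eta^2),$$
and the contribution of $\frac13$ is $\int\mathcal E$. By (16), the Schur complement of $Q$ on $\mathcal H_1$ takes the value $16\pi m\varepsilon+O(\varepsilon^{1+\sigma})$ at $f$. This gives nondegeneracy and the index.

By Lemma 9, $Q(\varphi-1,\chi)$ equals $-\int\chi\mathcal E$ plus a negligible form evaluated at $(1,\chi)$. This is $O(\eta)\|\chi\|$ in general, and $O(\eta^2)\|\chi\|$ on $\mathcal H_1$ by (15). The block structure then gives
$$\|\varphi-1\|\le C(\eta+\eta^2/\varepsilon)\le C\varepsilon^\sigma .$$
Hence $\|\varphi-1\|_{L^t(d\mu)}\le C_t\,\varepsilon^{\sigma-2/t}$, which is $o(1)$ for large $t$. The Jacobi operator applied to $\varphi-1$ is uniformly $o(1)$. Interior estimates on unit balls of $\Sigma$ give $\sup|\varphi-1|=o(1)$. ∎

**Proof of Theorem 1.** We use the continuity method, as in [NT2, N]. Enlarge $r_0$ if necessary, and let
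$$g^0=\frac{\cosh^2r}{\cosh^2r-2m/\sinh r}\,dr^2+\sinh^2r\,g_0$$
be the Schwarzschild–anti-de Sitter metric. Put $g^t=(1-t)g^0+tg$. Because the scalar curvature is linear in $h$ up to $O(e^{-2\tau r})$, these metrics satisfy (1) uniformly with $\upsilon=2\tau$. They all have mass vector $(m,0)$.

Fix $\rho_1$ so large that, for every $g^t$, all pinched surfaces with $\min r\ge\rho_1$ satisfy Proposition 10, $|r-s|\le1$ and $|A-I|\le\frac14$. Fix $s>\rho_1+2$. Consider the pairs $(t,\Sigma)$ such that $\Sigma$ is pinched for $g^t$, with $\min r\ge\rho_1$ and $H=2\coth s$.

This set is compact by elliptic estimates. Its defining inequalities hold strictly, and $Q$ is nondegenerate. By the implicit function theorem, it is a finite covering of $[0,1]$.

The fibre over $t=0$ is finite and $SO(3)$-invariant, so it consists of coordinate spheres. Their mean curvature $2(1+\sinh^{-2}r-2m\sinh^{-3}r)^{1/2}$ is strictly decreasing for large $r$, so this fibre has exactly one element. Hence the fibre over $t=1$ has exactly one element $\Sigma_s$. Since stable surfaces enclosing a large ball are pinched, this proves (b).

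The surface $\Sigma_s$ depends smoothly on $s$. Its normal speed $\varphi$ solves (24), so it is positive. Thus the radial graphs $\Sigma_s$ foliate a neighbourhood of infinity.

We have $Q(\varphi,\varphi)<0$, and the $Q$-orthogonal complement of $\varphi$ is the space of functions of mean zero. The stability claims therefore follow from the index.

Finally, (14), (16) and (21) give $\frac14(H^2-4)|\Sigma_s|_g=4\pi-16\pi m\varepsilon+O(\eta^2)$. So the Hawking mass satisfies
$$\sqrt{\frac{|\Sigma_s|_g}{16\pi}}\Big(1-\frac{(H^2-4)|\Sigma_s|_g}{16\pi}\Big)\to m .\qquad∎ \tag{25}$$

## 7. The isoperimetric profile at infinity

From now on, unmarked quantities refer to $g$. Call a smooth metric on $M$ *admissible* if $R\ge-6$, $H_{\partial M}\le2$, and the first condition in (1) holds for some $\tau>2$.

Let $g$ be admissible. Fix a large $r_1$ beyond which the coordinate spheres have mean curvature greater than $2$. We will use the expansions
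$$I_b'(v)=2+\frac{2\pi+o(1)}v,\qquad I_b''(v)=-\frac{2\pi+o(1)}{v^2}.$$
The inverse function $J=I_b^{-1}$ satisfies $J'\nearrow\frac12$ and $J(a)=\frac a2-\pi\log(1+a)+O(1)$.

We allow regions in the disjoint union $M\sqcup\mathbb H^3$. Let $I(v)$ be the infimum of the perimeter at volume $v$, and put
$$\Phi(\Omega)=|\Omega|-J(|\partial\Omega|),\qquad\Phi(v)=v-J(I(v)).$$
Coordinate balls show that $\liminf_{v\to\infty}\Phi(v)\ge\mathcal V(g)$.

### Minimizers

The infimum $I(v)$ is attained. Indeed, take a local limit of a minimizing sequence, and replace the part in $\mathbb H^3$ together with the part escaping to infinity by one ball in $\mathbb H^3$. The same argument shows that $I$ is lower semicontinuous.

By standard regularity theory (see [C, §3]), a minimizer $\Omega$ is bounded, and its boundary is $C^{1,\alpha}$, and smooth with constant mean curvature $H$ away from $\partial M$. For large $v$ we have $H>2$, by comparison at a farthest point. Outward variations show that $\partial\Omega$ has mean curvature at least $H$ weakly everywhere. By the maximum principle it does not touch $\partial M$. So $\partial\Omega$ is smooth and stable, though possibly disconnected.

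Moving the volume of $\Omega\cap B_\rho$ to a ball in $\mathbb H^3$ shows that $|\partial\Omega\cap B_\rho|\le Ce^{2\rho}$. Therefore
$$\int_{(\partial\Omega\cap M)\setminus B_\rho}e^{-\alpha r}\le C_\alpha e^{(2-\alpha)\rho}\qquad(\alpha>2). \tag{26}$$

**Lemma 11.** *For large $v$, the function $\Phi(v)$ is bounded, and the boundary of every minimizer has a component $\Sigma$ with $|\partial\Omega\setminus\Sigma|\le C$.*

*Proof.* Split the components of $\partial\Omega$ into two groups, of areas $a_1$ and $a_2$. Each group bounds, mod 2, a bounded subset of $\{r>r_1\}\sqcup\mathbb H^3$. By (26) and the isoperimetric inequality of $\mathbb H^3$, this subset has volume at most $J(a_i)+C$. The two subsets cover $\Omega\setminus B_{r_1}$, so
$$J(a_1+a_2)-C\le v\le J(a_1)+J(a_2)+C .$$
Taking $a_2=0$ bounds $\Phi$. In general, the expansion of $J$ gives $\min(a_1,a_2)\le C$. As this holds for every splitting, the second claim follows. ∎

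We call $\Sigma$ the *main component*.

Fix $2<\kappa<\min(\tau,3)$. Let $\Psi=\exp(-\int_{r_1}^r\omega)$, extended by $1$ over $B_{r_1}$. Here $\omega$ is smooth and nondecreasing, vanishes near $r_1$, and equals $\kappa$ for large $r$. Since $\omega^2-2\omega-\omega'\le\kappa^2-2\kappa<3$, for $r_1$ large we have
$$(3-\Delta)\Psi\ge c_0\Psi>0 . \tag{27}$$

**Proposition 12.** *For every admissible metric, $\Phi(v)\to\mathcal V(g)$ as $v\to\infty$.*

*Proof.* We must show that $\limsup\Phi\le\mathcal V(g)$. Replace $g$ by $(1+\delta\Psi)^4g$. By (27), the new metric is admissible and has $R>-6$ everywhere. By (26), $\limsup\Phi$ decreases by at most $C\delta$, and $\mathcal V$ changes by $O(\delta)$. So it suffices to treat the new metric for a fixed $\delta>0$. We enlarge $r_1$ accordingly.

Let $\Phi_0=\sup_W(|W|-\frac12|\partial W|)$. The divergence theorem, applied to the unit normal of the coordinate spheres, shows that we may restrict to $W\subset B_{r_1}$.

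*Step 1: $\liminf\Phi>\Phi_0$.* Let $B$ be a $b$-ball of large radius $L$ at distance $\rho>r_1$ from $o$, and let $z$ be its point nearest to $o$. On $B$ we have $\cosh r\ge\cosh\rho\,\cosh d(z,\cdot)$. By convexity of $B$, it follows that
$$\int_Be^{-\alpha r}+\int_{\partial B}e^{-\alpha r}\le C_\alpha e^{-\alpha\rho}\qquad(\alpha>2).$$
Hence, uniformly in $L$ and with integrals taken for $b$,
$$(|B|_g-|B|_b)-\tfrac12(|\partial B|_g-|\partial B|_b)=2\delta\Big(3\int_B\Psi-\int_{\partial B}\Psi\Big)+o(e^{-\kappa\rho}). \tag{28}$$
Let $d$ be the distance from the centre of $B$, and let $f=1-\cosh d/\cosh L$. Green's formula gives
$$3\int_B\Psi-\tanh L\int_{\partial B}\Psi=\int_Bf\,(3-\Delta_b)\Psi\ge c_1e^{-\kappa\rho},$$
with $c_1>0$ independent of $L$ and $\rho$. Fix $\rho$ large. Then (28) has a positive lower bound as $L\to\infty$. The regions $W\cup B$, with $W$ nearly attaining $\Phi_0$, prove the claim.

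*Step 2: a good sequence of volumes.* We use the second variation of the profile, in the manner of Bray [Br] and Chodosh [C]. Choose $T_j\to\infty$ with $\Phi(e^{T_j})\to\limsup\Phi$. Let $v_j$ maximize $\Phi(v)-(\log v-T_j)^2/T_j$ among large $v$. Then $|\log v_j-T_j|\le C\sqrt{T_j}$ and $\Phi(v_j)\to\limsup\Phi$. Moreover, $I$ is touched from below at $v_j$ by a smooth function $F$ with
$$F'(v_j)=2+\frac{2\pi+o(1)}{v_j},\qquad F''(v_j)=-\frac{2\pi+o(1)}{v_j^2}.$$

Let $\Omega_j$ be a minimizer of volume $v_j$. Its main component $\Sigma_j$ has area $(2+o(1))v_j$. Move $\Sigma_j$ with unit normal speed and compare with $F$. This gives $H=F'(v_j)$ and $Q(1,1)\ge F''(v_j)|\Sigma_j|^2$. Thus
$$(H^2-4)|\Sigma_j|\to16\pi,\qquad Q(1,1)\ge-8\pi-o(1).$$
By (2) and Gauss–Bonnet,
$$\frac12\int_{\Sigma_j}(R+6)\le8\pi-12\pi+2\pi\chi(\Sigma_j)+o(1)\le o(1).$$
Since $R>-6$ and $H$ is bounded, the monotonicity formula shows that $\Sigma_j$ leaves every compact subset of $M$.

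*Step 3: conclusion.* Let $W_j$ be the compact region cut off by $\Sigma_j$, and let $\Omega'_j=\Omega_j\setminus W_j$. As $H>0$, the set $\Omega_j$ lies on the inner side of $\Sigma_j$ near $\Sigma_j$. So $\partial\Omega'_j\subset\partial\Omega_j\setminus\Sigma_j$, which has bounded area. Therefore
$$\Phi(v_j)\le\big(|W_j|-J(|\Sigma_j|)\big)+\big(|\Omega_j'|-\tfrac12|\partial\Omega_j'|\big)+o(1).$$
We estimate the first bracket by (26) and the isoperimetric inequality of $\mathbb H^3$.

If $W_j$ misses $B_{r_1}$, the first bracket is at most $o(1)$ and the second is at most $\Phi_0$. By Step 1, this cannot happen for large $j$. So $W_j\supset B_{r_1}$. Then the first bracket is at most $\mathcal V(g)+o(1)$ and the second is at most $0$. ∎

## 8. Proof of Theorem 2

Let $\Omega_j$ be any minimizers with volumes tending to infinity. We show that they exhaust $M$. To do so we deform the metric in Proposition 12, in the spirit of the rigidity argument of Schoen and Yau [SY].

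### The limit

The inequality of Christodoulou–Yau [CY] gives $(H^2-4)|\Sigma|\le64\pi/3$ for a connected stable CMC surface when $R\ge-6$. Applied to the main components, it shows that $H_j\to2$.

By Lemma 3 and the area bounds, along a subsequence $\Omega_j\cap M\to\Omega_\infty$ in $L^1_{\rm loc}$. The boundaries converge locally smoothly to a properly immersed surface $\Sigma_\infty$ with $H=2$. It may be empty or disconnected, and we count its sheets separately.

Since $|\partial\Omega_j|\to\infty$, subtracting the mean from a test function changes $Q$ by $o(1)$. So $Q\ge0$ on all of $C_c^\infty(\Sigma_\infty)$.

Apply Proposition 12 to $g$ and to any other admissible metric $g'$, and evaluate $\Phi$ on $\Omega_j$ in both metrics. Using (26) to pass to the limit, we obtain
$$2\int_{M\setminus\Omega_\infty}(dv_{g'}-dv_g)+\int_{\Sigma_\infty}(d\mu_{g'}-d\mu_g)\ge0 . \tag{29}$$
The derivative of the left side at $g$ in a direction $k$ is
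$$\Lambda(k)=\int_{M\setminus\Omega_\infty}\operatorname{tr}k+\frac12\int_{\Sigma_\infty}\operatorname{tr}_{\Sigma_\infty}k .$$

For $\zeta\in C_c^\infty(M)$, let $\mathcal G\zeta$ be the decaying solution $\phi$ of
$$8(3-\Delta)\phi=\zeta\ \text{ in }M,\qquad\partial_n\phi=\phi\ \text{ on }\partial M .$$
By (27) and the maximum principle, $|\mathcal G\zeta|\le C\sup(|\zeta|/\Psi)\,\Psi$. Its first two derivatives are $O(\Psi)$ by Schauder estimates. If $\zeta\ge0$ is nonzero, then $\mathcal G\zeta>0$ on $M$, including $\partial M$. Put
$$\Pi(\zeta)=\Lambda\big(4(\mathcal G\zeta)g\big)=12\int_{M\setminus\Omega_\infty}\mathcal G\zeta+4\int_{\Sigma_\infty}\mathcal G\zeta .$$

**Claim.** *$\Omega_\infty=M$ and $\Sigma_\infty=\emptyset$.*

Suppose not. Then $\Pi(\zeta)>0$ for every nonzero $\zeta\ge0$. We derive a contradiction in three steps.

*Step 1: $R\equiv-6$.* Otherwise choose a nonzero $\zeta\ge0$ with compact support in $\{R>-6\}$. For $\delta>0$, consider $g_t=u_t^4g$ with $u_t=1+t(\delta\Psi-\mathcal G\zeta)$. Then
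$$R_{g_t}+6=u_t^{-4}(R+6)+t\big(8\delta(3-\Delta)\Psi-\zeta\big)+O(t^2\Psi),$$
and $\partial M$ has mean curvature $2-4t\delta+O(t^2)$. So $g_t$ is admissible for small $t>0$. Differentiating (29) and letting $\delta\to0$ gives $\Pi(\zeta)\le0$, a contradiction.

Now let $k$ be a compactly supported symmetric tensor with $\dot H(k)=0$ on $\partial M$. Write $\dot R(k)$ for the linearized scalar curvature. The same argument, applied to $\big(1+t(\delta\Psi-\mathcal G\dot R(k))\big)^4(g+tk)$, gives
$$\Pi(\dot R(k))\le\Lambda(k). \tag{30}$$

*Step 2: $\partial M$ is umbilic.* Let $d$ be the distance from $\partial M$, and let $A_d$ and $H_d$ be the second fundamental form and mean curvature of its level sets. Take a smooth $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Put $k_\epsilon=\chi(d/\epsilon)\mathring A_d$.

This tensor is tangential and trace-free, so it does not change $H_d$ to first order. From $R=2K-2\partial_dH_d-H_d^2-|A_d|^2$ we get, on $\{d\le\epsilon\}$,
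$$\dot R(k_\epsilon)=-\epsilon^{-1}\chi'(d/\epsilon)|\mathring A_d|^2+O(1).$$
By the trace inequality, these functions are bounded in the dual of $W^{1,1}$. They converge weakly to the measure $|\mathring A_0|^2d\mu_{\partial M}$.

By $W^{1,p}$ estimates with $p>3$ and the maximum principle, $\Psi^{-1}\mathcal G\dot R(k_\epsilon)$ converges uniformly. The limit is positive unless $\mathring A_0=0$. On the other hand,
$$\Lambda(k_\epsilon)=-\frac12\int_{\Sigma_\infty}k_\epsilon(\nu,\nu)\to0,$$
because $\nu=\pm n$ wherever $\Sigma_\infty$ meets $\partial M$. So (30) forces $\mathring A_0=0$.

*Step 3: the Ricci direction.* Put $S=\operatorname{Ric}+2g$. By Step 1 it is trace-free and divergence-free. It is not identically zero, because $\mathbf m\ne0$ and the mass is a flux of $S$ at infinity [He].

On $\partial M$ we have $A=I$, so the Codazzi equation gives $S(n,\cdot)^\top=0$. Then (3) gives $\dot H(-S)=-\frac12S(n,n)$.

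Let $X$ be a compactly supported vector field equal to $n$ on $\partial M$. Then $\dot H(\mathcal L_Xg)=-S(n,n)$ and $\dot R(\mathcal L_Xg)=0$. By the divergence theorem,
$$\Lambda(\mathcal L_Xg)=\lim_j\,(H_j-2)\int_{\partial\Omega_j}\langle X,\nu\rangle=0 .$$
Let $\chi_L=\chi(r-L)$. Applying (30) to $k=-\chi_LS-\frac12\mathcal L_Xg$ gives
$$\Pi\big(\chi_L|S|^2-\langle S,\nabla^2\chi_L\rangle\big)\le\frac12\int_{\Sigma_\infty}\chi_LS(\nu,\nu).$$
Since $|S|=o(\Psi)$, the left side has a positive lower limit as $L\to\infty$. The function $S(\nu,\nu)$ is integrable by (26). Hence $\int_{\Sigma_\infty}S(\nu,\nu)>0$.

By (2), however, the potential of $Q$ on $\Sigma_\infty$ is
$$|\mathring A|^2+S(\nu,\nu)=\tfrac12|\mathring A|^2-K .$$
So $-\Delta+K\ge0$ on each component. By Fischer-Colbrie–Schoen [FS], each noncompact component is conformally a plane or a cylinder. On every component, the constant $1$ is therefore a limit of cutoff functions with Dirichlet energy tending to zero. Stability gives $\int_{\Sigma_\infty}S(\nu,\nu)\le0$. This contradiction proves the Claim.

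### Conclusion

By the Claim, $\Omega_j\supset B_{\rho_j}$ with $\rho_j\to\infty$. By Lemma 3, the principal curvatures of every component of $\partial\Omega_j$ tend to $1$. Each component is then a sphere with $\sup|K|\to0$, so its area tends to infinity by Gauss–Bonnet.

By Lemma 11, $\partial\Omega_j$ is connected for large $j$. In particular, $\Omega_j$ has no part in $\mathbb H^3$. By Theorem 1(b), $\partial\Omega_j$ is a leaf. Since the sequence was arbitrary, every minimizer of large volume is cut off by a leaf. Its volume determines that leaf, which proves existence and uniqueness.

Finally, parametrize the leaves by their area $a$. By (25),
$$\frac{d\Phi}{da}=\frac1H-\Big(4+\frac{16\pi}a\Big)^{-1/2}=\big(4\pi^{3/2}m+o(1)\big)a^{-3/2}.$$
Integrating and using Proposition 12 gives
$$v-J(a)=\mathcal V(g)-\big(8\pi^{3/2}m+o(1)\big)a^{-1/2}.$$
Solving for $a$ gives the stated expansion. ∎
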